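\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ol}{\overline}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\sech}{sech}
\def\madm{m_{\mathrm{ADM}}}
\def\mhi{m_{\mathrm{HI}}}
\def\mext{m_{\mathrm{ext}}}
\def\mout{m_{\mathrm{out}}}
\def\minn{m_{\mathrm{inner}}}

\begin{document}

\title[The Bartnik and Huisken--Ilmanen masses]{Equality of the Bartnik and Huisken--Ilmanen quasi-local masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bartnik mass of a region is the infimum of the ADM masses of its extensions that have nonnegative scalar curvature and no horizons. Huisken and Ilmanen studied a variant in which the extension may contain black holes away from the region, and they conjectured that the two versions agree. We prove this conjecture. The proof shows that the black holes of any exterior region can be replaced by matter, without creating a minimal surface and without changing the metric outside a small neighborhood of the horizon. By contrast, we show that Bray's outward-minimizing condition, and the condition that only the complement of the region be free of horizons, give masses that differ from Bartnik's by arbitrarily large factors. We also prove that Bray's inner mass of large spheres converges to the ADM mass in the time-symmetric setting.
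\end{abstract}

\maketitle

\section{Introduction}

Seeking a measure of the mass of a bounded region in general relativity, Bartnik proposed in \cite{Ba1} to localize the ADM mass. For a compact Riemannian 3-manifold $\Omega$ of nonnegative scalar curvature, he set
$$m_B(\Omega)=\inf\{\madm(M) : \Omega\subset M,\ M \text{ horizon-free}\}.$$
Here \emph{horizon-free} means that $M$ is asymptotically flat, has nonnegative scalar curvature and no boundary, and contains no closed minimal surface. Some restriction on minimal surfaces is needed, since otherwise $\Omega$ could be hidden behind a small neck and the infimum would vanish.

G. Huisken and T. Ilmanen \cite{HI} enlarged the class of competitors to all \emph{exterior regions}. These may have a minimal boundary, representing black holes, but contain no other closed minimal surface. We write $\mhi(\Omega)$ for the resulting infimum; precise definitions are in Section \ref{sec_background}. This version was later adopted by Bartnik \cite{Ba3}. Using inverse mean curvature flow, Huisken and Ilmanen proved that it is nontrivial:

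\begin{thm}[{\cite[Section 9]{HI}}]
\label{thm_pos}
If $\Omega$ is not flat, then $\mhi(\Omega)>0$.
\end{thm}

Evidently $\mhi\le m_B$. Huisken and Ilmanen conjectured that equality holds for regions with no horizon of their own (see \cite{HI} and the account in \cite[Section 5]{J2}). In other words, placing black holes near $\Omega$ should not lower the infimum. This is part of the broader question of which of the many no-horizon conditions in the literature define the same mass, recorded as open in \cite{J2, Mc2}. J. Jauregui \cite{J2} and S. McCormick \cite{Mc1} reconciled the possible \emph{boundary} conditions along $\partial\Omega$ under outward-minimizing hypotheses, and \cite{J2} proves an inequality between two of the no-horizon versions. To our knowledge the conjecture itself has remained open. Our main result confirms it:

\begin{thm}
\label{thm_main}
For every region $\Omega$, we have $\mhi(\Omega)=m_B(\Omega)$.
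\end{thm}

In fact the two infima are taken over the same set of numbers, as a consequence of the following statement.

\begin{thm}
\label{thm_fill}
Let $(M,g)$ be an exterior region, and let $W$ be a neighborhood of $\partial M$. There is a horizon-free manifold $(\hat M,\hat g)$, obtained by attaching a ball to each component of $\partial M$, such that $\hat g=g$ on $M\setminus W$.
\end{thm}

The number of black holes is arbitrary, and their horizons need not be strictly stable.

Capping off a strictly stable minimal sphere with positive scalar curvature is possible using the collars of C. Mantoulidis and R. Schoen \cite{MS} (cf. \cite{MM}). The difficulty is to exclude new minimal surfaces, which could enter a cap and also reach far into $M$, perhaps joining several caps. We construct caps that are swept out by strictly mean convex spheres. We then use B. White's theory of mean convex mean curvature flow \cite{Wh} to show that a minimal surface whose boundary is close to $\partial M$ is entirely close to $\partial M$.

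We prove two further results. The first concerns the other common no-horizon conditions. Let $\mext$ be the mass obtained by forbidding closed minimal surfaces only in the complement of $\Omega$. Let $\mout$ be H. Bray's version \cite{Br}, in which $\partial\Omega$ is instead required to be outward-minimizing. Neither agrees with $m_B$, even up to a constant factor.

\begin{thm}
\label{thm_diff}
For every $C>0$ there are Riemannian 3-balls $\Omega_1$ and $\Omega_2$ of positive scalar curvature, whose boundaries have positive Gauss and mean curvature, such that
\begin{align*}
m_B(\Omega_1)&\le 4, & C&\le m_H(\partial\Omega_1)\le \mout(\Omega_1)<\infty,\\
\mext(\Omega_2)&\le 4, & C&\le m_B(\Omega_2)<\infty.
\end{align*}
\end{thm}

Here $m_H$ is the Hawking mass, which is therefore not a lower bound for Bartnik's original mass on this class of regions.

The second concerns Bray's inner mass, which is defined by putting black holes in rather than taking them out. Bray and P. Chru\'sciel conjectured that it recovers the ADM mass at infinity \cite[Conjecture 4.5]{BC}. We prove the time-symmetric case in Section \ref{sec_inner}; see Theorem \ref{thm_inner}.

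\section{Motivation and examples}
\label{sec_examples}

The following examples illustrate the theorems. Only the formulas of Section \ref{sec_rot} are used in the proofs.

\subsection{Rotationally symmetric metrics}
\label{sec_rot}
Let $\gamma_*$ be the unit round metric on $S^2$, let $z=\log|x|$ on $\R^3\setminus\{0\}$, and consider
\begin{equation}
\label{eqn_rot}
g=e^{2\psi(z)}(dz^2+\gamma_*)=e^{2(\psi-z)}\delta,\qquad p:=\psi'=\tanh q,
\end{equation}
where $q$ is a smooth function on $\R$. The scalar curvature of $g$ and the mean curvature of the centered spheres are
\begin{equation}
\label{eqn_rot_RH}
R=2e^{-2\psi}(1-p^2)(1-2q'),\qquad H=2pe^{-\psi}.
\end{equation}
If $q=z_0-z$ near $-\infty$, then $e^\psi=\rho\sech(z-z_0)$ there for a constant $\rho$. In that case $g$ extends smoothly over the origin as part of a round 3-sphere of radius $\rho$. If $q'=\frac12$ near $+\infty$, then $g$ is there a Schwarzschild metric of mass $\frac12e^\psi(1-p^2)$.

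\subsection{One black hole}
The Schwarzschild exterior is given by $q=z/2$ for $z\ge0$. Given $\epsilon>0$, keep $q$ on $[\epsilon,\infty)$, and continue it to the left as a positive function with $q'\le\frac12$ and with $q'=-1$ near $-\infty$. By \eqref{eqn_rot_RH}, the new metric has $R\ge0$ and all centered spheres are strictly mean convex, so it is horizon-free. This is Theorem \ref{thm_fill} for Schwarzschild space.

\subsection{Two black holes}
When two black holes are brought together, a common horizon appears at some critical separation. Just before this happens, the exterior region is arbitrarily close to containing an additional minimal surface. The room available for modifying the metric should therefore depend on the global geometry of $M$. Lemma \ref{lemma_confine} supplies this room.

\subsection{A long neck}
If $q$ is small and positive on a long interval, then \eqref{eqn_rot} contains a long, nearly cylindrical neck. Its length has little effect on the ADM mass. A surface that runs down the neck along a great circle has large area and almost no mean curvature, so it can have large Hawking mass. As far as we know, this observation goes back to \cite{HI}. For Theorem \ref{thm_diff} we need such a surface that has positive Gauss and mean curvature and is outward-minimizing in some other extension.

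\section{Background}
\label{sec_background}

All metrics are smooth unless otherwise stated, and minimal surfaces may be immersed. We write $R$ for scalar curvature. The Gauss curvature, second fundamental form, and mean curvature of a surface are $K$, $A$, and $H$. The sign is such that Euclidean spheres have $H>0$ for the outward normal.

\begin{definition}
A complete, connected Riemannian 3-manifold $(M,g)$ with compact, possibly empty, boundary is \textbf{asymptotically flat (AF)} if $R$ is integrable and the complement of a compact set is diffeomorphic to $\R^3$ minus a ball, with
$$|g_{ij}-\delta_{ij}|+|x||\partial g_{ij}|+|x|^2|\partial^2g_{ij}|=O(|x|^{-\tau})$$
for some $\tau>\frac12$. With $S_r=\{|x|=r\}$, its \textbf{ADM mass} is
$$\madm(M,g)=\frac1{16\pi}\lim_{r\to\infty}\int_{S_r}(\partial_ig_{ij}-\partial_jg_{ii})\frac{x^j}{r}\,dA.$$
\end{definition}

\begin{definition}
An \textbf{exterior region} is an AF manifold $M$ with $R\ge0$ such that $\partial M$ is minimal and every closed minimal surface in $M$ is contained in $\partial M$. It is \textbf{horizon-free} if $\partial M=\emptyset$.
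\end{definition}

\begin{definition}
\label{def_masses}
A \textbf{region} is a compact, connected Riemannian 3-manifold $\Omega$ with nonempty boundary and $R\ge0$. An \textbf{extension} of $\Omega$ is an AF manifold $M$ with $R\ge0$, together with an isometric embedding of $\Omega$ in the interior of $M$. Each of the following is the infimum of $\madm(M)$ over the indicated extensions, with $\inf\emptyset=\infty$.
\begin{itemize}
\item $m_B(\Omega)$: $M$ is horizon-free.
\item $\mhi(\Omega)$: $M$ is an exterior region.
\item $\mext(\Omega)$: $\partial M=\emptyset$, and $M\setminus\inte\Omega$ contains no closed minimal surface.
\item $\mout(\Omega)$: $\partial M=\emptyset$, and $\partial\Omega$ is \emph{outward-minimizing}, meaning that no surface enclosing $\Omega$ has less area than $\partial\Omega$.
\end{itemize}
\end{definition}

As in the formulation of the conjecture in \cite[Section 5]{J2}, the black holes of an extension are disjoint from $\Omega$. Note that $m_B$ is monotone under inclusion and scales like a length. The Hawking mass of a closed surface is
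$$m_H(\Sigma)=\sqrt{\frac{|\Sigma|}{16\pi}}\left(1-\frac1{16\pi}\int_\Sigma H^2\right).$$
We use three more facts from \cite{HI} (Lemma 4.1, Section 1, and the Geroch monotonicity formula, respectively; for (c) see also \cite[Section 4]{Mc2}).

\begin{thm}[\cite{HI}]
\label{thm_HI}
\leavevmode
\begin{enumerate}[(a)]
\item An exterior region is diffeomorphic to $\R^3$ minus finitely many open balls with disjoint closures, and its boundary minimizes area in its homology class.
\item A smooth compact domain $\Omega$ in an AF manifold without boundary has an enclosing surface of least area. Any such surface is compact, and is smooth and minimal away from $\Omega$.
\item If in (b) the manifold has $R\ge0$ and $\partial\Omega$ is connected and outward-minimizing, then $\madm\ge m_H(\partial\Omega)$.
\end{enumerate}
\end{thm}

Next we recall the level set flow in an AF manifold without boundary \cite{Il, Wh}. A family of sets $Y_t$ that is closed in spacetime is a \emph{weak set flow} if every smooth mean curvature flow of closed surfaces that is disjoint from it at one time stays disjoint from it. The level set flow $F_t(X)$ of a compact set $X$ is the weak set flow starting at $X$ that contains every weak set flow starting in $X$.

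\begin{thm}[{\cite[Sections 3 and 11]{Wh}}]
\label{thm_White}
Let $X$ be a compact three-dimensional domain with smooth, strictly mean convex boundary. Then $F_{t'}(X)\subset\inte F_t(X)$ for $t'>t\ge0$. The boundary of $\bigcap_tF_t(X)$ is a finite, possibly empty, union of smooth closed minimal surfaces.
\end{thm}

We close with two elementary tools. Let $f$ be a function without critical points, and orient its level sets by $\nabla f$. If they are strictly mean convex, then the restriction of $f$ to a minimal surface has no interior local maximum. We refer to this as the \emph{maximum principle}.

Second, under a conformal change $\tilde g=v^4g$,
\begin{equation}
\label{eqn_conf}
\tilde R=v^{-5}(Rv-8\Delta v),\qquad \tilde H=v^{-2}\left(H+4v^{-1}\partial_\nu v\right).
\end{equation}
On a compact set where $\nabla f\ne0$, there is a constant $\Lambda$ with $|\Delta f|<\Lambda|\nabla f|^2$. Since $\Delta(h\circ f)=h''|\nabla f|^2+h'\Delta f$, on this set
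\begin{equation}
\label{eqn_super}
h'>0\ \text{ and }\ h''\le-\Lambda h'\quad\Longrightarrow\quad\Delta(h\circ f)<0.
\end{equation}

\section{Mean convex caps}
\label{sec_caps}

In this section we construct the balls that replace the black holes (Lemma \ref{lemma_cap}) and show how to attach them (Lemma \ref{lemma_glue}). Write $\ol B_r=\{y\in\R^3:|y|\le r\}$.

\begin{definition}
A \textbf{cap} is a metric of positive scalar curvature on $\ol B_1$ for which every sphere $\{|y|=r\}$, $0<r\le1$, is strictly mean convex.
\end{definition}

The next proof is based on the collar of \cite{MS}. Collars in the borderline case, where the first eigenvalue of $-\Delta+K$ vanishes, were constructed by A. Chau and A. Martens \cite{CM}.

\begin{lemma}
\label{lemma_cap}
Let $\gamma$ be a metric on $S^2$ admitting a function $\phi>0$ with $-\Delta\phi+K\phi\ge0$. Then there is a cap whose boundary is isometric to $(S^2,\gamma)$.
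\end{lemma}

\begin{proof}
By uniformization we may write $\gamma=e^{2w}\gamma_*$. With $\phi=e^f$, the hypothesis reads
\begin{equation}
\label{eqn_hyp}
1-\Delta_*(w+f)-|df|_*^2\ge0.
\end{equation}
For $\theta\in[0,1]$, let $\gamma_\theta=c_\theta e^{2\theta w}\gamma_*$ and $\phi_\theta=e^{\theta f}$. The constant $c_\theta$ is chosen so that $\gamma_\theta$ has the same area as $\gamma$. Put $P_\theta=K_{\gamma_\theta}-\phi_\theta^{-1}\Delta_{\gamma_\theta}\phi_\theta$. By \eqref{eqn_hyp},
$$c_\theta e^{2\theta w}P_\theta=1-\theta\Delta_*(w+f)-\theta^2|df|_*^2\ge1-\theta+\theta(1-\theta)|df|_*^2.$$
Hence $P_\theta\ge c(1-\theta)$ for some $c>0$. By Moser's argument, we may pull back $\gamma_\theta$ and $\phi_\theta$ by a smooth family of diffeomorphisms, equal to the identity at $\theta=0$, so that the area form of $\gamma_\theta$ is independent of $\theta$. The bound on $P_\theta$ is unaffected, and $\gamma_1$ is still isometric to $\gamma$.

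Choose a smooth function $\theta:[0,1]\to[0,1]$ that vanishes near $0$, is less than $1$ on $[0,1)$, and equals $1-(1-t)^2$ near $t=1$. Then $(\theta')^2\le C(1-\theta)$ for some $C$. For a constant $a>0$, define on $S^2\times[0,1]$
$$g_0=a^2\phi_{\theta(t)}^2\,dt^2+\gamma_{\theta(t)}.$$
The level sets of $t$ are minimal, because their area form is constant. The variation formula for $H$ and the Gauss equation therefore give
$$R_{g_0}=2P_{\theta(t)}-|A|^2\ge 2c(1-\theta)-C'a^{-2}(\theta')^2,$$
with $C'$ independent of $a$. Fix $a$ so large that $R_{g_0}\ge c(1-\theta)$.

Near $t=0$ the metric $g_0$ is a round cylinder. Close it off there with a metric $d\ell^2+b(\ell)^2\gamma_*$, where $b$ is concave, has the form $\rho\sin(\ell/\rho)$ near $\ell=0$, and eventually equals the radius of the cylinder. This piece has $b'\ge0$ and scalar curvature $2(1-(b')^2)/b^2-4b''/b>0$. We obtain a metric on $\ol B_1$, still called $g_0$, with $R\ge0$, and with $R>0$ in the interior. The spheres $\{|y|=r\}$ have $H\ge0$, and $H>0$ for $r$ up to some $r_0\in(0,1)$.

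It remains to make these inequalities strict. Take $\Lambda$ as in \eqref{eqn_super} for the function $|y|$ on $\{r_0\le|y|\le1\}$. Let $h$ be a smooth nondecreasing function that is constant near $0$ and equals $-e^{-\Lambda r}$ for $r\ge r_0$. Set $v=1+\epsilon(h(|y|)-h(1))$ with $\epsilon>0$ small. By \eqref{eqn_conf} and \eqref{eqn_super}, the metric $v^4g_0$ has $R>0$ where $|y|\ge r_0$. It has $R>0$ on $\ol B_{r_0}$ because $\epsilon$ is small. By \eqref{eqn_conf}, all of the spheres are now strictly mean convex. Finally, $v=1$ on the boundary.
\end{proof}

\begin{lemma}
\label{lemma_glue}
Let $(\ol B_1,g_-)$ be a cap. Let $g_+$ be a metric with $R\ge0$ on $E=S^2\times[0,s_0)$, where $s_0\le\infty$, such that the level sets of the coordinate $s$ are strictly mean convex for $s>0$. Suppose $\partial\ol B_1$ is isometrically identified with $\{s=0\}$, and that the mean curvatures there satisfy $H_->H_+$.

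Given $r\in(0,1)$ and $s_1\in(0,s_0)$, there are a constant $c>0$ and a smooth metric $\hat g$ with $R\ge0$ on $\ol B_1\cup E$ such that:
\begin{enumerate}[(i)]
\item $\hat g=cg_-$ on $\ol B_r$, and $\hat g=g_+$ on $\{s\ge s_1\}$.
\item Let $0\le r'\le r$, and let $Y\subset\ol B_1\cup E$ be compact. If each point of $Y\setminus\ol B_{r'}$ is an interior point of a minimal surface contained in $Y$, then $Y\subset\ol B_{r'}$.
\end{enumerate}
In particular, taking $r'=0$, there is no closed minimal surface in $(\ol B_1\cup E,\hat g)$.
\end{lemma}

\begin{proof}
We may decrease $s_1$. Let $h(s)=-e^{-1/(s_1-s)}$ for $s<s_1$, and $h(s)=0$ otherwise. On $[0,s_1)$ we have $h'>0$ and
$$h''=-\left((s_1-s)^{-2}-2(s_1-s)^{-1}\right)h',$$
so \eqref{eqn_super} applies once $s_1$ is small. Put $v=1+\epsilon h(s)$ and $c=v(0)^4$. Replace $g_+$ with $v^4g_+$ and $g_-$ with $cg_-$. The boundary metrics still agree. By \eqref{eqn_conf}, we have $R\ge0$ on $E$ and $R>0$ on $\{s<s_1\}$, and every level set of $s$, including $\{s=0\}$, is strictly mean convex. For small $\epsilon>0$ we thus have $H_->H_+>0$.

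Let $t$ be the signed distance to the interface, positive in $E$. We give $\ol B_1\cup E$ the smooth structure defined by Fermi coordinates. Choose $t_1>0$ so that $\{|t|\le t_1\}$ is a tubular neighborhood, disjoint from $\ol B_r$ and from $\{s\ge s_1\}$, in which the level sets of $t$ are strictly mean convex. Then choose $s_2>0$ and $t_2\in(0,t_1)$ with
$$\{0\le t\le t_2\}\subset\{s<s_2\},\qquad\{s\le s_2\}\subset\{0\le t<t_1\}.$$
By Lemma \ref{lemma_corner} in the Appendix, we can smooth the metric within $\{|t|<t_2\}$, keeping $R>0$ there and keeping the level sets of $t$ strictly mean convex. This defines $\hat g$, and (i) holds.

For (ii), we apply the maximum principle three times. If $Y$ met $\{s>s_2\}$, it would be violated at a maximum point of $s$ on $Y$. Hence $Y\subset\ol B_1\cup\{s\le s_2\}$. If $Y$ met $\{|t|<t_1\}$, it would now be violated at a maximum point of $t$. Hence $Y$ lies in the part of $\ol B_1$ on which $\hat g$ is the cap metric. A maximum point of $|y|$ on $Y$ must then lie in $\ol B_{r'}$.
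\end{proof}

\section{Proof of Theorems \ref{thm_main} and \ref{thm_fill}}
\label{sec_proof}

Let $(M,g)$ be an exterior region. We may assume $\partial M\ne\emptyset$. By Theorem \ref{thm_HI}(a), each component of $\partial M$ is a sphere. Attach a closed ball to each one, and extend $g$ smoothly over these balls in an arbitrary way. Call the result $\tilde M$, and let $Z$ be the union of the closed balls. The manifold $\tilde M$ is only auxiliary, and its scalar curvature plays no role.

We first describe $M$ near its boundary, by a standard implicit function argument.

\begin{lemma}
\label{lemma_collar}
Each component $S$ of $\partial M$ admits a function $\phi>0$ with $-\Delta\phi+K\phi\ge0$. Moreover, $S$ has a collar neighborhood $S\times[0,s_0)$ in $M$ whose leaves $S\times\{s\}$ are strictly mean convex for $s>0$.
\end{lemma}

\begin{proof}
Let $\nu$ point into $M$. For small $u\in C^{2,\alpha}(S)$, let $H(u)$ be the mean curvature of the normal graph of $u$ in $\tilde M$. The linearization of $H$ at $0$ is
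$$L=-\Delta-\mathrm{Ric}(\nu,\nu)-|A|^2=-\Delta+K-\tfrac12(R+|A|^2).$$
Let $\phi>0$ be a first eigenfunction of $L$, with eigenvalue $\lambda$. For small $s\ge0$, the graph of $s\phi$ has area at least $|S|$, by Theorem \ref{thm_HI}(a). Hence $\lambda\ge0$. Since $R\ge0$, the first claim follows.

All other eigenvalues of $L$ are positive, so $L$ is invertible on the $L^2$-orthogonal complement of $\phi$. The implicit function theorem gives, for small $|s|$, functions $w_s\perp\phi$ and numbers $\mu(s)$ with $w_0=0$ and
$$H(s\phi+w_s)=\mu(s)\phi.$$
They are smooth by elliptic regularity. Differentiating at $s=0$ and projecting to $\phi^\perp$ shows that $\partial_sw_s=0$ at $s=0$. Thus the graphs of $s\phi+w_s$, for $0\le s<s_0$, foliate a collar of $S$ in $M$.

Since $M$ has no closed minimal surface in its interior, $\mu$ does not vanish on $(0,s_0)$. If $\mu$ were negative there, the leaves would have less area than $S$, contradicting Theorem \ref{thm_HI}(a). So $\mu>0$.
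\end{proof}

The next lemma is the global step. It is in the spirit of M. Gromov's construction of mean convex functions in the absence of minimal hypersurfaces \cite{Gr}.

\begin{lemma}
\label{lemma_confine}
For every open neighborhood $U$ of $\partial M$ in $M$, there is a neighborhood $V\subset U$ of $\partial M$ with the following property. Every compact minimal surface $N$ in $M$ with $\partial N\subset V$ is contained in $V$.
\end{lemma}

\begin{proof}
Let $X\subset\tilde M$ be the compact domain bounded by a coordinate sphere so large that it and all larger coordinate spheres are strictly mean convex. Since $\partial Z$ is minimal, the constant family $t\mapsto Z$ is a weak set flow. Therefore $Z$ is contained in
$$X_\infty:=\bigcap_{t\ge0}F_t(X).$$
By Theorem \ref{thm_White}, $\partial X_\infty$ is a union of closed minimal surfaces. It misses $\inte Z$, so it lies in $M$, and hence in $\partial M$. The set $\inte M$ is connected, is disjoint from $\partial X_\infty$, and is not contained in $X_\infty$. It is thus disjoint from $X_\infty$, which shows that $X_\infty=Z$.

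The sets $F_t(X)$ are compact and nested, and $Z\cup U$ is open. So $F_T(X)\subset Z\cup U$ for some finite $T$. Put $V=M\cap F_T(X)$. This is a neighborhood of $\partial M$, because
$$Z\subset F_{T+1}(X)\subset\inte F_T(X).$$

Let $N$ be a compact minimal surface in $M$ with $\partial N\subset V$. The maximum principle, applied to $|x|$, gives $N\subset X$. We claim that
$$Y_t=N\cup F_t(X),\qquad 0\le t\le T,$$
is a weak set flow. Consider a smooth flow of closed surfaces that is disjoint from $Y_t$ at some time. It stays disjoint from $F_t(X)$, which contains $\partial N$ for all $t\le T$. A first contact with $N$ would thus occur at an interior point of $N$. As $N$ is a static solution of mean curvature flow, the parabolic strong maximum principle rules this out, and the claim follows.

Since $Y_0=X$, the maximality of the level set flow gives $Y_T\subset F_T(X)$. In particular $N\subset V$.
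\end{proof}

\medskip

We now prove Theorem \ref{thm_fill}. Choose disjoint collars as in Lemma \ref{lemma_collar} whose union $U$ lies in $W$. Let $V$ be given by Lemma \ref{lemma_confine}, and choose $s_1>0$ so that $\{s\le2s_1\}\subset V$ in each collar.

By Lemmas \ref{lemma_collar} and \ref{lemma_cap}, each component of $\partial M$ is isometric to the boundary of a cap, and there $H_->0=H_+$. Attach each cap to its collar using Lemma \ref{lemma_glue}, with this value of $s_1$. The result is an AF manifold $(\hat M,\hat g)$ without boundary and with $R\ge0$. We have $\hat g=g$ outside the caps and the sets $\{s<s_1\}$.

Suppose $\hat N$ is a connected closed minimal surface in $\hat M$. Choose a regular value $s'\in(s_1,2s_1)$ of the function $s$ on the part of $\hat N$ in the collars. Let $N$ be what remains of $\hat N$ after removing its points in the caps and in $\{s<s'\}$. Then $N$ is a compact, possibly empty, minimal surface for the original metric $g$, and $\partial N\subset V$. By Lemma \ref{lemma_confine}, $N\subset U$. Hence $\hat N$ lies in the union of a single cap and its collar. This contradicts Lemma \ref{lemma_glue}, and Theorem \ref{thm_fill} is proved.

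Theorem \ref{thm_main} follows. Every horizon-free extension of $\Omega$ is an exterior region, so $\mhi(\Omega)\le m_B(\Omega)$. Conversely, let $M$ be an extension of $\Omega$ that is an exterior region. Apply Theorem \ref{thm_fill} with a bounded neighborhood $W$ of $\partial M$ that is disjoint from $\Omega$. Then $\hat M$ is a horizon-free extension of $\Omega$ with the same ADM mass as $M$. \qed

\begin{remark}
Since the ADM mass is preserved exactly, the infimum defining $\mhi(\Omega)$ is attained if and only if the infimum defining $m_B(\Omega)$ is attained.
\end{remark}

\section{Inequivalent no-horizon conditions}
\label{sec_diff}

In this section we prove Theorem \ref{thm_diff}. Both regions are the Euclidean ball
$$\Omega=\{|x-\tfrac12e_1|\le\tfrac12\}=\{|x|^2\le x^1\},$$
equipped with a metric of the form \eqref{eqn_rot}. Its boundary $\Sigma$ passes through the center of symmetry, and $z\le0$ on $\Omega$.

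Let $\eta=10^{-3}$ and $L\ge10^3$. In both cases we normalize $\psi(0)=0$ and require
\begin{align*}
q&=-z-L-1 &&\text{on }(-\infty,-L-2], & q'&\le0 &&\text{on }[-L-2,-L],\\
0&\le q'\le\tfrac12 &&\text{on }[1,2], & q'&=\tfrac12 &&\text{on }[2,\infty).
\end{align*}
On $[-L,1]$, the two metrics are defined as follows.
\begin{itemize}
\item For $g_1$, take $q=1/L$.
\item For $g_2$, take $q=-\eta$ on $[-L,-3]$ and $q=\eta$ on $[-2,1]$, with $0\le q'\le3\eta$ in between.
\end{itemize}
Let $\Omega_i=(\Omega,g_i)$. By Section \ref{sec_rot}, each $(\R^3,g_i)$ is smooth and AF, with $R\ge0$ everywhere and $R>0$ on $\{|x|\le e\}$. Since $|p|<1$,
\begin{equation}
\label{eqn_mass4}
\madm(\R^3,g_i)\le\tfrac12e^{\psi(2)}\le\tfrac12e^2<4.
\end{equation}

\subsection{The geometry of the boundary}
Write $g_i=e^{2\omega}\delta$, where $\omega=\psi-z$ is smooth on $\R^3$. On a Euclidean sphere with center $a$ and radius $\rho$, the Euclidean unit normal satisfies $2\rho\,x\cdot\nu=|x|^2+\rho^2-|a|^2$. The mean curvature of this sphere in $g_i$ is therefore
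\begin{equation}
\label{eqn_H_sphere}
H=e^{-\omega}\left(\frac2\rho+2\partial_\nu\omega\right)=\frac{e^{-\omega}}{\rho}\left(1+p+(1-p)\frac{|a|^2-\rho^2}{|x|^2}\right).
\end{equation}
Thus $\Sigma$ and all smaller concentric spheres are strictly mean convex. This includes the point $0\in\Sigma$, where $p$ tends to $1$.

For the Euclidean metric on $\Sigma\setminus\{0\}$, we have $\Delta z=-2$ and $|\nabla z|^2=e^{-2z}-1$. The Gauss curvature of $\Sigma$ in $g_i$ is then
$$K=e^{-2\omega}(4-\Delta\omega)=e^{-2\omega}\left(2(1+p)-p'(e^{-2z}-1)\right).$$
This is positive wherever $p'\le0$, and also in the limit at the origin. The only remaining case is that of $g_2$ with $-3\le z\le-2$. There the expression in parentheses is at least $2(1-\eta)-3\eta e^6>0$.

The Euclidean area of $\Sigma\cap\{|x|\le r\}$ is $\pi r^2$ for $r\le1$. Together with \eqref{eqn_H_sphere}, this gives
$$|\Sigma|=2\pi\int_{-\infty}^0e^{2\psi}\,dz,\qquad\int_\Sigma H^2=8\pi\int_{-\infty}^0(1+p)^2e^{2z}\,dz.$$
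For both metrics, $\psi\ge-1$ and $|p|\le\eta$ on $[-L,0]$. Hence $|\Sigma|\ge2\pi e^{-2}L$, and
$$\int_\Sigma H^2\le4\pi(1+\eta)^2+16\pi e^{-2L}<8\pi.$$
By Theorem \ref{thm_HI}(c),
\begin{equation}
\label{eqn_hawking}
\mout(\Omega_i)\ge m_H(\Sigma)\ge\frac1{2e}\sqrt{\frac L8}.
\end{equation}

\subsection{Finiteness}
We construct a horizon-free extension of $\Omega_i$ in which $\Sigma$ is strictly outward-minimizing. Let $\Omega'$ be a slightly larger Euclidean ball concentric with $\Omega$. By continuity, $(\Omega',g_i)$ is a cap, and its boundary has positive Gauss curvature. Let $H_-$ be the mean curvature of $\partial\Omega'$.

We use the quasi-spherical extensions of Bartnik \cite{Ba2} and Y. Shi and L.-F. Tam \cite[Theorem 2.1]{ST}. Given a metric of positive Gauss curvature on $S^2$ and a function $H_+>0$, there is a scalar-flat AF metric on $S^2\times[0,\infty)$ that induces these data on its boundary and has strictly mean convex leaves. Take the metric of $\partial\Omega'$ and $H_+=\frac12H_-$. Apply Lemma \ref{lemma_glue}, with $\ol B_r$ corresponding to $\Omega$, and multiply the resulting metric by $c^{-1}$. This gives a horizon-free extension of $\Omega_i$.

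To see that $\Sigma$ is outward-minimizing, we compare a least-area enclosure with mean convex barriers, as in \cite[Section 5]{J1}. By Theorem \ref{thm_HI}(b) and Lemma \ref{lemma_glue}(ii), every enclosing surface of least area lies in $\Omega$, and so equals $\Sigma$. Thus $m_B(\Omega_i)$ and $\mout(\Omega_i)$ are finite.

\subsection{The first region}
For $g_1$ we have $q>0$ everywhere, so all centered spheres are strictly mean convex. By the maximum principle, $(\R^3,g_1)$ is horizon-free. Hence $m_B(\Omega_1)\le4$ by \eqref{eqn_mass4}. With \eqref{eqn_hawking} and $L$ large, this proves the first half of Theorem \ref{thm_diff}.

\subsection{The second region}
The metric $g_2$ has minimal centered spheres, but they cross $\Sigma$. Suppose $N$ is a closed minimal surface in $(\R^3\setminus\inte\Omega,g_2)$. Since $p>0$ for $z\ge-2$, the maximum principle gives $|x|<e^{-2}$ on $N$. Let $\vartheta$ be the angle between $x$ and $e_1$. Outside $\inte\Omega$ we have $\cos\vartheta\le|x|$, so $\vartheta>\pi/3$ on $N\setminus\{0\}$.

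Define a smooth function $f(\vartheta)$ on $\{\vartheta\ge\pi/3\}\subset S^2$, up to a constant, by
$$\frac{f'}{\sqrt{1+(f')^2}}=\frac12\cot\frac\vartheta2.$$
This is possible because the right side is at most $\sqrt3/2$ and is odd about $\vartheta=\pi$. In the metric $dz^2+\gamma_*$, the level sets of $z-f$ have mean curvature
$$-\frac1{\sin\vartheta}\,\frac{d}{d\vartheta}\left(\frac12\sin\vartheta\cot\frac\vartheta2\right)=\frac12.$$
Since $p\ge-\eta$, their mean curvature in $g_2$ is
$$e^{-\psi}\left(\frac12+\frac{2p}{\sqrt{1+(f')^2}}\right)>0.$$
The function $z-f$ tends to $-\infty$ at the origin, so it attains a maximum on $N\setminus\{0\}$. This contradicts the maximum principle. Therefore $\mext(\Omega_2)\le4$, by \eqref{eqn_mass4}.

Finally, $\Omega$ contains the Euclidean ball $D_L=e^{-L-2}\Omega$. On $D_L$, in the coordinate $\xi=e^{L+1}x$, we have
$$g_2=\frac{4\rho_L^2}{(1+|\xi|^2)^2}|d\xi|^2,\qquad\rho_L=e^{\psi(-L-2)}\cosh1.$$
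Thus $D_L$ is a fixed ball $D$ in the unit 3-sphere, scaled by $\rho_L$. Moreover $\rho_L\to\infty$ as $L\to\infty$, since $\psi(-L-2)\ge(L-3)\tanh\eta-5$. By monotonicity and Theorem \ref{thm_pos},
$$m_B(\Omega_2)\ge\rho_L\,m_B(D)\ge\rho_L\,\mhi(D)\longrightarrow\infty.$$
This completes the proof of Theorem \ref{thm_diff}. \qed

\begin{remark}
Two further variants appear in the literature. In $\mext$ one may forbid only the minimal surfaces that surround $\Omega$, as in \cite{AJ}. In $\mout$ one may require $\partial\Omega$ to be strictly outward-minimizing. The proof shows that Theorem \ref{thm_diff} holds with either change. We do not decide whether these changes affect the values of $\mext$ and $\mout$.
\end{remark}

\section{The inner mass of large spheres}
\label{sec_inner}

Let $(M,g)$ be AF without boundary, with $R\ge0$, and let $\Sigma$ bound a compact domain. Consider all complete manifolds with $R\ge0$ and finitely many AF ends that contain the part of $M$ outside $\Sigma$. For each, let $\mathcal A$ be the infimum of the areas of surfaces separating the end of $M$ from the other ends. Bray's \emph{inner mass} $\minn(\Sigma)$ is the supremum of $\sqrt{\mathcal A/16\pi}$. It is monotone under enclosure, and the Riemannian Penrose inequality gives $0\le\minn(\Sigma)\le\madm(M,g)$; see \cite{Br}.

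\begin{thm}
\label{thm_inner}
For $(M,g)$ as above, $\displaystyle\lim_{r\to\infty}\minn(S_r)=\madm(M,g)$.
\end{thm}

By monotonicity, the same limit holds along any exhaustion. The conjecture in \cite{BC} is stated for general initial data, which we do not treat. The proof is a gluing argument of the type introduced by J. Corvino \cite{Co}. The idea that a small surplus of exterior mass removes the obstructions to gluing is due, for vacuum data, to S. Czimek and I. Rodnianski \cite{CR}. The use of Bogovskii operators follows Y. Mao, S.-J. Oh, and Z. Tao \cite{MOT}.

\begin{proof}
We may assume $m=\madm(M,g)>0$ and $\frac12<\tau<1$. Fix $\epsilon\in(0,m/2)$, and let $g_m=(1+\frac m{2|x|})^4\delta$. For large $r$, let $g^r$ and $g_m^r$ be the metrics with components $g_{ij}(rx)$ and $(g_m)_{ij}(rx)$. Then $k=g^r-g^r_m$ is $O(r^{-\tau})$ in $C^2$ on the annulus $Q=\{2<|x|<3\}$.

Let $\cD h=\partial_i\partial_jh_{ij}-\Delta\tr h$ be the linearized scalar curvature at $\delta$. If $h=O(r^{-\tau})$ in $C^2$, then
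\begin{equation}
\label{eqn_lin}
R(\delta+h)=\cD h+O(r^{-2\tau})=\cD h+o(r^{-1}).
\end{equation}
In the same way, $\cD(g-g_m)=R(g)+O(|x|^{-2-2\tau})$ is integrable near infinity. After rescaling, this gives $\int_Q|\cD k|=o(r^{-1})$.

Fix a cutoff $0\le\chi\le1$ that equals $0$ near $\{|x|\le2\}$ and $1$ near $\{|x|\ge3\}$. The function $f=\cD(\chi k)-\chi\cD k$ is compactly supported in $Q$. It involves at most one derivative of $k$, so it is $O(r^{-\tau})$ in $C^1$. We claim that
\begin{equation}
\label{eqn_moments}
\int_Q\ell f=o(r^{-1})\qquad\text{for }\ell=1,x^1,x^2,x^3.
\end{equation}
For such $\ell$, the function $\ell\,\cD h$ is the divergence of
$$U_\ell(h)_j=\ell(\partial_ih_{ij}-\partial_j\tr h)-h_{ij}\partial_i\ell+(\tr h)\partial_j\ell.$$
It thus suffices to show that the flux of $U_\ell(k)$ through $S_3$ is $o(r^{-1})$. For $\ell=1$, this flux is $r^{-1}$ times that of $U_1(g-g_m)$ through $S_{3r}$, which tends to zero because the masses agree. For $\ell=x^i$, it is $r^{-2}$ times the flux of $U_\ell(g-g_m)$ through $S_{3r}$. For fixed large $r_0$, the latter equals
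$$O(1)+\int_{r_0<|x|<3r}x^i\,\cD(g-g_m)=o(r),$$
by dominated convergence. This proves \eqref{eqn_moments}.

Subtracting a combination of four fixed bump functions, we write $f=f_0+f_1$, where $f_0\in C_c^\infty(Q)$ is orthogonal to the affine functions and $f_1=o(r^{-1})$ in $C^1$. Bogovskii's operator \cite[Section III.3]{Ga} assigns to each $\varphi\in C_c^\infty(Q)$ of mean zero a vector field $Y\in C^\infty_c(Q)$ with $\Div Y=\varphi$ and $\|Y\|_{W^{j+1,4}}\le C_j\|\varphi\|_{W^{j,4}}$. Apply it to $f_0$. The components of the result have mean zero, since $\int Y^i=-\int x^if_0$, so we may apply it again to each of them. After symmetrizing, we obtain a symmetric tensor $\sigma\in C_c^\infty(Q)$ with $\partial_i\partial_j\sigma_{ij}=f_0$. By the embedding $W^{3,4}\subset C^2$, it is $O(r^{-\tau})$ in $C^2$. Note that $\cD(\sigma-\frac12(\tr\sigma)\delta)=f_0$. Define, on $\R^3\setminus\{0\}$,
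$$\bar g=g_m^r+\chi k-\sigma+\tfrac12(\tr\sigma)\delta.$$
This metric equals $g^r_m$ for $|x|\le2$ and $g^r$ for $|x|\ge3$. By \eqref{eqn_lin},
\begin{equation}
\label{eqn_Rbar}
R(\bar g)=\chi R(g^r)+o(r^{-1})\ge-o(r^{-1})\qquad\text{on }Q.
\end{equation}

We absorb the error by a conformal change. Let $\kappa$ be a smooth nonincreasing function equal to $1$ on $(0,1]$, to $e^{-1/(4-t)}$ on $[2,4)$, and to $0$ on $[4,\infty)$. Set
$$h(x)=-\int_{|x|}^\infty\frac{\kappa(t)}{t^2}\,dt,\qquad u=1+\frac m{2r|x|},\qquad\hat g=\left(1+\frac{\epsilon h}{ru}\right)^4\bar g.$$
Then $-|x|^{-1}\le h\le0$ and $\Delta_\delta h=\kappa'/|x|^2\le0$. For $|x|\le2$ we have $\hat g=(u+\epsilon h/r)^4\delta$, which has $R\ge0$. For $2\le|x|<4$, the function $h$ and its first two derivatives are $O(|\kappa'|)$. So, for large $r$,
$$\Delta_{\bar g}(h/u)=\frac{\kappa'}{|x|^2}+O(r^{-\tau}|\kappa'|)\le\frac{\kappa'}{2|x|^2}.$$
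On $Q$, this contributes at least a fixed positive multiple of $\epsilon/r$ to the scalar curvature in \eqref{eqn_conf}, which dominates the error in \eqref{eqn_Rbar}. Hence $\hat g$ has $R\ge0$ everywhere.

The metric $r^2\hat g$ on $\{|x|\ge4\}$ is isometric to the part of $M$ outside $S_{4r}$. On $\{0<|x|\le1\}$ we have $h=b-|x|^{-1}$ for a constant $b\ge0$. There $r^2\hat g$ is a Schwarzschild metric of mass $(1+\epsilon b/r)(m-2\epsilon)$, including its horizon and its second end. For large $r$, the coordinate spheres have $H>0$ outside the horizon and $H<0$ inside it. The divergence theorem, applied to their unit normal field, shows that the horizon has least area among surfaces separating the two ends. Thus $\minn(S_{4r})\ge m-2\epsilon$ for all large $r$, and the theorem follows.
\end{proof}

\section*{Appendix: smoothing a mean convex corner}

Here we prove the smoothing statement used in Lemma \ref{lemma_glue}. Mollification in Fermi coordinates is due to P. Miao \cite{Mi}, and smoothings that preserve positive scalar curvature are constructed in \cite{BMN}. We include a proof because we also need to control the mean curvature of the leaves.

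\begin{lemma}
\label{lemma_corner}
Let $S$ be a closed surface, and let $dt^2+\gamma_t$ be a continuous metric on $S\times[-t_1,t_1]$. Suppose that on each of the closed halves $\{\pm t\ge0\}$ it is smooth, has $R>0$, and has strictly mean convex level sets of $t$. Suppose also that the one-sided mean curvatures at $t=0$ satisfy $H_->H_+$. Then for each $t_2\in(0,t_1)$ there is a smooth metric, equal to the given one for $|t|\ge t_2$, that has $R>0$ and strictly mean convex level sets of $t$.
\end{lemma}

\begin{proof}
With dots denoting $t$-derivatives, a metric of this form satisfies
\begin{equation}
\label{eqn_fermi}
H=\tfrac12\tr_\gamma\dot\gamma,\qquad R=2K_\gamma-\tr_\gamma\ddot\gamma+\tfrac34|\dot\gamma|_\gamma^2-\tfrac14(\tr_\gamma\dot\gamma)^2.
\end{equation}
Let $\zeta_\epsilon$ be an even mollifier supported in $[-\epsilon,\epsilon]$ and nonincreasing on $[0,\epsilon]$. Let $\chi(t)$ be a fixed cutoff supported in $(-t_2,t_2)$ and equal to $1$ near $0$. Consider the smooth metric $dt^2+\gamma_t^\epsilon$, where
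$$\gamma^\epsilon=\chi\,(\zeta_\epsilon*\gamma)+(1-\chi)\gamma$$
and the convolution is in $t$. On $\{|t|\ge\epsilon\}$ we have $\gamma^\epsilon-\gamma=O(\epsilon)$ in $C^2$, so both conclusions hold there for small $\epsilon$.

For $|t|\le\epsilon$, put $\beta(t)=\int_{-\infty}^t\zeta_\epsilon$, and let the subscripts $\pm$ denote one-sided values at $t=0$. Then $\gamma^\epsilon_t=\gamma_0+O(\epsilon)$ in $C^2(S)$, and
\begin{align*}
\dot\gamma^\epsilon&=\beta\dot\gamma_++(1-\beta)\dot\gamma_-+O(\epsilon),\\
\ddot\gamma^\epsilon&=\beta\ddot\gamma_++(1-\beta)\ddot\gamma_-+\zeta_\epsilon(t)(\dot\gamma_+-\dot\gamma_-)+O(\epsilon).
\end{align*}
Substituting into \eqref{eqn_fermi} gives $H=\beta H_++(1-\beta)H_-+O(\epsilon)>0$, and
$$R=\beta R_++(1-\beta)R_-+\big(2(H_--H_+)+O(\epsilon)\big)\zeta_\epsilon(t)+O\big(\beta(1-\beta)\big)+O(\epsilon).$$
The term $O(\beta(1-\beta))$ comes from the part of \eqref{eqn_fermi} that is quadratic in $\dot\gamma$. The symmetry and monotonicity of $\zeta_\epsilon$ give
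$$\beta(1-\beta)\le\min(\beta,1-\beta)\le\epsilon\,\zeta_\epsilon(t).$$
This term is therefore absorbed by the one containing $H_--H_+$. Hence $R\ge\min(R_+,R_-)-O(\epsilon)>0$ for small $\epsilon$.
\end{proof}

\end{document}
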